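# The Erdős–Sárközy conjecture on sequences with no term dividing the sum of two larger terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set $A$ of positive integers has *property P* if no element divides the sum of two larger elements. In 1970 Erdős and Sárközy conjectured that $\sum_{a\in A}1/a$ converges for every such set. We prove this, and show that the sum is bounded by an absolute constant. We also determine how large the counting function of such a set can be for all large $x$. The threshold is
$$x\exp\Big(-(1+o(1))\frac{\log\log x\,\log\log\log x}{\log\log\log\log x}\Big).$$
The proof combines the large sieve with an arithmetic set-pair inequality.

## 1. Introduction

A set $A\subseteq\mathbb N$ has **property P** if there are no $a<b<c$ in $A$ with $a\mid b+c$. Write $A(x)=|A\cap[1,x]|$. Throughout, $\log_j$ is the $j$-fold iterated natural logarithm.

### Previous work

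Erdős and Sárközy [7] proved that a set with property P has $A(x)=o(x)$. They also showed that, for any $f(x)\to\infty$, some such set has $A(x)>x/f(x)$ infinitely often. So the main question is how often these sets can be dense. They made three conjectures about sets with property P.

1. If $A\subseteq[1,n]$, then $|A|\le\lfloor n/3\rfloor+1$.
2. For some $\eta>0$, one has $A(x)<x^{1-\eta}$ infinitely often.
3. The series $\sum_{a\in A}1/a$ converges.

Bedert [2] proved the first conjecture for large $n$, under the convention that $b=c$ is also forbidden. Our upper bounds use only the weaker hypothesis stated above, and our construction satisfies Bedert's stronger one. Our results therefore hold under either convention.

For pairwise coprime sets, Schoen [10] proved that $A(x)<2x^{2/3}$ infinitely often, and Baier [1] gained a factor of order $\log x$. In the other direction, Erdős and Sárközy gave an example with $A(x)\sim\sqrt x/\log x$. Elsholtz and Planitzer [6] obtained
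$$A(x)\gg \frac{\sqrt x}{\sqrt{\log x}\,(\log_2x)^2(\log_3x)^2}.$$
In 2026 the second conjecture was disproved by a construction found by a Google DeepMind prover [12]. Refinements from the discussion at [4] give a set with
$$A(x)\ge x\exp\big(-O(\log_2x\,\log_3x)\big)\qquad\text{for all large }x.$$

To my knowledge the third conjecture, which is the remaining part of Erdős Problem #12 [4], has stayed open. The only general upper bounds I know for infinite sets are $A(x)=o(x)$ and those valid for all primitive sets. For example, under Bedert's convention, Behrend's theorem [3] gives $\sum_{a\in A,\,a\le x}1/a\ll\log x/\sqrt{\log_2x}$.

### New results

We prove the third conjecture in a uniform form and for any number of summands. For $r\ge2$, say that $A$ has **property $\mathrm P_r$** if there are no $a<b_1<\dots<b_r$ in $A$ with $a\mid b_1+\dots+b_r$. Thus $\mathrm P_2$ is property P.

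**Theorem 1.** *There is an absolute constant $C$ such that every set $A$ with property P satisfies*
$$\sum_{a\in A}\frac1a\le C.$$
*More generally, the supremum of $\sum_{a\in A}1/a$ over sets with property $\mathrm P_r$ is $\log r+O(1)$, uniformly in $r\ge2$.*

Next we find the correct replacement for the second conjecture. Put
$$F_\lambda(x)=x\exp\Big(-\frac{\log_2x\,\log_3x}{\log_4x-\log_5x+\lambda}\Big),\qquad \lambda_*=-\log\log2=0.3665\ldots$$

**Theorem 2.**

(a) *If $A$ has property P and $\lambda>\lambda_*$, then $A(x)<F_\lambda(x)$ for all integers $x$ outside a set of logarithmic density zero.*

(b) *There is a set $A$ with property P such that, for every $\lambda<\lambda_*$, we have $A(x)>F_\lambda(x)$ for all sufficiently large $x$.*

The upper bounds come from counting the scales on which $A$ is dense. For $k\ge0$ let
$$\delta_k(A)=2^{-k}\,\big|A\cap[2^k,2^{k+1})\big|.$$
Let $K(\delta)$ be the supremum of $\#\{k:\delta_k(A)\ge\delta\}$ over all sets with property P.

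**Theorem 3.** *The quantity $K(\delta)$ is finite for every $\delta>0$. As $L=\log(1/\delta)\to\infty$,*
$$\log K(\delta)=\frac{L}{\log L}\big(\log_2L-\log_3L+\lambda_*+o(1)\big).$$
*In particular, $K(\delta)=\delta^{-o(1)}$.*

### Outline

Call a positive integer *$y$-smooth* if all its prime factors are at most $y$, and *$y$-rough* if all its prime factors exceed $y$. The integer $1$ is both.

Suppose that $A$ has density at least $\delta$ on many well-separated scales, and put $y=\delta^{-10}$. On the $j$-th scale we keep only the elements with one well-chosen $y$-smooth part $s_j$. The large sieve shows that the rough parts cannot prevent divisibility (Section 3). So, after a small pruning, property P forces sums of two elements from scale $j$ to avoid the multiples of $s_i$ for every $i<j$.

We then choose a random integer $R$. For each $j$ we consider the event that $s_j$ divides $R$ and $R$ divides a sum from scale $j$. These events are disjoint, and each has probability at least $\delta^{o(1)}$ (Sections 2 and 4). This bounds the number of scales. Section 5 gives the matching construction.

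The only outside results used are standard elementary estimates (Chebyshev, Mertens, Stirling) and the large sieve inequality (2) below. We write $\tau$ for the divisor function and $v_p$ for the $p$-adic valuation.

## 2. An arithmetic set-pair inequality

The first lemma is in the spirit of reverse hypercontractivity [9]. We prove it by induction on coordinates, in the manner of Talagrand [11].

**Lemma 4.** *Let $0<\alpha\le1$. Let $\Omega=\Omega_1\times\dots\times\Omega_n$ be a product of nonempty finite sets, and let $B,C\subseteq\Omega$ have densities $\beta,\gamma$. Form a random set $I\subseteq\{1,\dots,n\}$ by omitting the indices independently, each with probability at least $4^{-\alpha}$. Then*
$$\mathbb P\big(\text{some }b\in B\text{ and }c\in C\text{ agree in every coordinate in }I\big)\ge(\beta\gamma)^\alpha .$$

*Proof.* We induct on $n$. The statement is trivial if $n=0$ or $\beta\gamma=0$.

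For $z\in\Omega_n$, let $B_z,C_z\subseteq\Omega_1\times\dots\times\Omega_{n-1}$ be the sections with last coordinate $z$, and let $\beta_z,\gamma_z$ be their densities. Put
$$\beta^*=\max_z\beta_z,\qquad\gamma^*=\max_z\gamma_z,\qquad\mu=\max_z\frac{\beta_z\gamma_z}{\beta^*\gamma^*}\in[0,1].$$

If $n\notin I$, apply the induction hypothesis to a largest section of $B$ and a largest section of $C$. If $n\in I$, apply it to $B_z,C_z$ for a value $z$ attaining $\mu$. With $\pi=\mathbb P(n\notin I)\ge4^{-\alpha}$, the required probability is at least
$$(\beta^*\gamma^*)^\alpha\big(\pi+(1-\pi)\mu^\alpha\big)\ge\Big(\frac{\beta^*\gamma^*}4\Big)^\alpha\big(1+(4\mu)^\alpha-\mu^\alpha\big).$$
Since $t^\alpha$ is concave and $\mu\le1$, we have $(\mu+3\mu)^\alpha-\mu^\alpha\ge(1+3\mu)^\alpha-1$. So the probability is at least $\big(\beta^*\gamma^*(1+3\mu)/4\big)^\alpha$.

Finally, $u+v\le1+uv$ for $u,v\in[0,1]$. Take $u=\beta_z/\beta^*$ and $v=\gamma_z/\gamma^*$, and average over $z$. This gives $\beta/\beta^*+\gamma/\gamma^*\le1+\mu$. Hence
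$$\beta\gamma\le\beta^*\gamma^*\frac{(1+\mu)^2}4\le\beta^*\gamma^*\frac{1+3\mu}4.\qquad\square$$

For real $\kappa\ge3$, define $\theta=\theta(\kappa)$ by
$$2^{-\theta}=2-\zeta(\kappa)=1-\sum_{v\ge1}(v+1)^{-\kappa}.$$
The function $\theta$ is positive, continuous and decreasing. Since $2-\zeta(3)>0.797>2^{-1/3}$ and $\zeta(\kappa)-1\sim2^{-\kappa}$, we have
$$\theta(3)<\frac13,\qquad\theta(\kappa)\sim\frac{2^{-\kappa}}{\log2}\quad(\kappa\to\infty).\tag{1}$$

The next lemma is an arithmetic analogue of the set-pair inequalities of Bollobás [5] and Tuza [13]. The use of disjoint random events comes from the standard proofs of those inequalities.

**Lemma 5.** *Let $s_1,\dots,s_J$ be positive integers and let $h_1,\dots,h_J$ be integers. Let $G_1,\dots,G_J\subseteq\mathbb Z$ be periodic sets, with densities $g_1,\dots,g_J$. Suppose that*
$$s_i\nmid s_j(x+x'+h_j)\qquad\text{whenever }i<j\text{ and }x,x'\in G_j.$$
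*Then, for every $\kappa\ge3$,*
$$\sum_{j=1}^J\tau(s_j)^{-\kappa}g_j^{\theta(\kappa)}\le1.$$

*Proof.* Let $Q$ be a common period of the $G_j$ that is divisible by every $s_j$. Choose a random divisor $R$ of $Q$ as follows. The valuations $v_p(R)$ for $p\mid Q$ are independent, with
$$\mathbb P(v_p(R)=v)=(v+1)^{-\kappa}\qquad(1\le v\le v_p(Q)).$$
The remaining mass, which is at least $2^{-\theta}$, is placed at $v=0$.

Let $I_j$ be the set of primes dividing $R$ but not $s_j$. Let $E_j$ be the event that both of the following hold:

(i) $v_p(R)=v_p(s_j)$ for every prime $p\mid s_j$;

(ii) there are $x,x'\in G_j$ such that $p^{v_p(Q)}\mid x+x'+h_j$ for every $p\in I_j$.

Event (i) has probability $\tau(s_j)^{-\kappa}$. Event (ii) is independent of (i), since it depends only on the valuations at primes not dividing $s_j$.

To estimate (ii), apply Lemma 4 in $\mathbb Z/Q\mathbb Z=\prod_{p\mid Q}\mathbb Z/p^{v_p(Q)}\mathbb Z$, with
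$$B=G_j,\qquad C=-G_j-h_j,\qquad I=I_j,\qquad\alpha=\theta/2.$$
It shows that (ii) has probability at least $g_j^\theta$. Thus $\mathbb P(E_j)\ge\tau(s_j)^{-\kappa}g_j^\theta$.

On $E_j$ we have $s_j\mid R$, and $R\mid s_j(x+x'+h_j)$ for some $x,x'\in G_j$. If $E_i$ and $E_j$ both held with $i<j$, then $s_i\mid R\mid s_j(x+x'+h_j)$, contrary to the hypothesis. So the events $E_j$ are disjoint, and their probabilities sum to at most $1$. $\square$

## 3. Rough divisors of sums

Write $e(t)=e^{2\pi it}$ and $\widehat B(t)=\sum_{b\in B}e(bt)$. We use the classical large sieve inequality (see [8]). If $B$ lies in a set of $H$ consecutive integers and $U\ge1$, then
$$\sum_{d\le U}\ \sum_{\substack{u\bmod d\\(u,d)=1}}|\widehat B(u/d)|^2\le(H+U^2)|B|.\tag{2}$$

**Lemma 6.** *Let $X,y\ge1$, and let $H\ge yX$ be an integer. Let $M\subseteq[X,2X)$ be a set of $y$-rough integers. Let each of $B,C\subseteq\mathbb Z$ lie in a set of $H$ consecutive integers, and suppose that*
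$$|M|\sqrt{|B||C|}>36XH/y.$$
*Then, for every $y$-smooth $q$ and every integer $h$, there are $m\in M$, $b\in B$ and $c\in C$ with $m\mid q(b+c)+h$.*

*Proof.* By orthogonality,
$$\sum_{m\in M}m\cdot\#\{(b,c)\in B\times C:m\mid q(b+c)+h\}
=\sum_{m\in M}\sum_{d\mid m}\sum_{\substack{u\bmod d\\(u,d)=1}}e\Big(\frac{uh}d\Big)\widehat B\Big(\frac{uq}d\Big)\widehat C\Big(\frac{uq}d\Big).$$
The terms with $d=1$ contribute $|M||B||C|$.

Every other $d$ that occurs satisfies $y<d<2X$, is coprime to $q$, and divides at most $2X/d$ elements of $M$. The total contribution of these terms is therefore bounded in absolute value by
$$\sum_{y<d<2X}\frac{2X}d\sum_{\substack{u\bmod d\\(u,d)=1}}|\widehat B(u/d)\widehat C(u/d)|.$$
Split this sum into ranges $U<d\le2U$, where $U=2^iy<2X$ and $i\ge0$. These values satisfy $\sum1/U\le2/y$ and $\sum U\le4X$. By Cauchy–Schwarz and (2), the sum is at most
$$\sum_U\frac{2X}U(H+4U^2)\sqrt{|B||C|}\le\Big(\frac{4XH}y+32X^2\Big)\sqrt{|B||C|}\le\frac{36XH}y\sqrt{|B||C|}.$$
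This is less than $|M||B||C|$, so the original count is positive. $\square$

## 4. Counting the dense scales

In this section $\delta=e^{-L}$, where $L$ exceeds a sufficiently large absolute constant. Put
$$y=\delta^{-10},\qquad Z=e^{L^3},\qquad V=\prod_{p\le y}(1-1/p)^{-1}.$$
Mertens' theorem gives $V\le20L$. The words "smooth" and "rough" refer to this $y$.

### Choosing a smooth part

**Lemma 7.** *Let $N\ge1$ and $u\ge1$. Let $E\subseteq[N,2N)$ be a set of at least $\delta N$ integers. For smooth $s$, put*
$$M(s)=\{m\text{ rough}:sm\in E\},\qquad\gamma(s)=\frac{|M(s)|}{N/s}.$$
*Then some smooth $s$ satisfies*
$$s\le Z,\qquad\gamma(s)\ge\delta^2,\qquad\gamma(s)\,\tau(s)^{-u}\ge\tfrac12\,\delta\,(20L)^{-2^u}.$$

*Proof.* All sums over $s$ below run over smooth numbers. Every positive integer factors uniquely as a smooth number times a rough number. Hence $\sum_s\gamma(s)/s=|E|/N\ge\delta$. Also $\gamma(s)\le2$ for all $s$.

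The terms with $\gamma(s)<\delta^2$ contribute at most $\delta^2V\le\delta/4$ to this sum.

Put $\sigma=1/\log y=1/(10L)$, so that $p^\sigma\le e$ for $p\le y$. The terms with $s>Z$ contribute at most
$$2Z^{-\sigma}\prod_{p\le y}(1-p^{\sigma-1})^{-1}\le\exp\big(-L^2/10+O(\log L)\big)\le\delta/4.$$
Therefore
$$\sum_{s\le Z,\ \gamma(s)\ge\delta^2}\frac{\gamma(s)}s\ge\frac\delta2.\tag{3}$$

By convexity, $(1+t)^u\le1+(2^u-1)t$ for $0\le t\le1$. So for every integer $v\ge0$,
$$(v+1)^u=\prod_{i=1}^v\Big(1+\frac1i\Big)^u\le\prod_{i=1}^v\Big(1+\frac{2^u-1}i\Big)=\binom{2^u+v-1}{v}.$$
The binomial series now gives
$$\sum_s\frac{\tau(s)^u}s\le\prod_{p\le y}(1-1/p)^{-2^u}\le(20L)^{2^u}.$$
Comparing this with (3) proves the lemma. $\square$

### The main estimate

**Proposition 8.** *There is an absolute constant $L_0$ with the following property. Let $r\ge2$, let $A$ have property $\mathrm P_r$, and let $\delta=e^{-L}$ with $L\ge L_0$. For $\kappa\ge3$ and $\theta=\theta(\kappa)$, put*
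$$W_\kappa=\Big(8\,\delta^{-1}(20L)^{2^{\kappa/\theta}}\Big)^{\theta}.$$
*Then*
$$\#\{k:2^k\ge r,\ \delta_k(A)\ge\delta\}\le10L^3\,W_\kappa.$$

*Proof.* Call a sequence $N_1,\dots,N_J$ *admissible* if
$$N_1\ge rZ^3,\qquad N_{j+1}\ge Z^3N_j,\qquad|A\cap[N_j,2N_j)|\ge\delta N_j$$
for all relevant $j$. Steps 1–4 show that an admissible sequence with $J\le1/\delta$ has $J\le W_\kappa$. Step 5 deduces the proposition.

**Step 1: smooth parts.** Apply Lemma 7 to $A\cap[N_j,2N_j)$ with $u=\kappa/\theta$. We obtain a smooth number $s_j\le Z$ and a set $M_j\subseteq[X_j,2X_j)$ of rough integers, where $X_j=N_j/s_j$. They satisfy $s_jm\in A$ for all $m\in M_j$. Writing $|M_j|=\gamma_jX_j$, we have
$$\gamma_j\ge\delta^2,\qquad\tau(s_j)^{-\kappa}(\gamma_j/4)^\theta\ge1/W_\kappa.\tag{4}$$

Since $X_j\ge rZ^{3j-1}$, we have $r\le\delta^3X_j\le|M_j|$. Set aside any $r-2$ elements of $M_j$. Let $h_j$ be their sum, and let $M_j'$ be the rest of $M_j$. If $r=2$, then $h_j=0$ and $M_j'=M_j$.

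**Step 2: pruning.** For $i<j$ put $d_{ij}=s_i/\gcd(s_i,s_j)\le Z$.

Fix $j$. Call a residue class modulo $d_{ij}$ *light* if it contains fewer than $\delta^4X_j/d_{ij}$ elements of $M_j'$. Let $M_j''$ consist of the elements of $M_j'$ that lie in no light class, for any $i<j$.

For each $i$, the light classes contain at most $\delta^4X_j$ elements of $M_j'$ in total. Since $J\le1/\delta$,
$$|M_j''|\ge\gamma_jX_j-r-J\delta^4X_j\ge(\gamma_j-2\delta^3)X_j\ge\gamma_jX_j/2.$$

Let $Q_j=\prod_{i<j}d_{ij}$, so that $Q_j\le Z^{j-1}\le X_j$. Define the periodic set
$$G_j=M_j''+Q_j\mathbb Z.$$
Each class modulo $Q_j$ contains at most $2X_j/Q_j$ integers of $[X_j,2X_j)$. Hence $G_j$ has density at least $\gamma_j/4$. Moreover, for each $i<j$, no element of $G_j$ lies in a light class modulo $d_{ij}$, because $d_{ij}\mid Q_j$.

**Step 3: using property $\mathrm P_r$.** We claim that
$$s_i\nmid s_j(x+x'+h_j)\qquad\text{for all }i<j\text{ and }x,x'\in G_j.\tag{5}$$
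Suppose this fails for some $i,j,x,x'$. Put $d=d_{ij}$. Then $d\mid x+x'+h_j$.

The classes of $x$ and $x'$ modulo $d$ are not light. So each contains at least $\delta^4X_j/d\ge2$ elements of $M_j'$. We can therefore choose disjoint subsets $x+dB$ and $x'+dC$ of $M_j'$ with
$$|B|,|C|\ge\frac{\delta^4X_j}{3d}.$$
(If the two classes coincide, split their elements into two nearly equal parts.)

Each of $B,C$ lies in a set of $H=\lceil X_j/d\rceil$ consecutive integers, and
$$H\ge N_j/Z^2\ge ZN_i\ge yX_i.$$
Also $|B|,|C|\ge\delta^4H/6$. By (4),
$$|M_i|\sqrt{|B||C|}\ge\frac{\delta^6X_iH}6>\frac{36X_iH}y.$$

Apply Lemma 6 with $M=M_i$, $q=d$ and $h=x+x'+h_j$. It gives $m\in M_i$, $b\in B$ and $c\in C$ such that $m$ divides
$$n=(x+db)+(x'+dc)+h_j.$$
We also have $d\mid n$, and so $s_i\mid s_jn$. Since $s_i$ is smooth and $m$ is rough, they are coprime. Thus $s_im\mid s_jn$.

Now $s_im$ is an element of $A$ smaller than $2N_i\le N_j$, while $s_jn$ is a sum of $r$ distinct elements of $A\cap[N_j,2N_j)$. This contradicts property $\mathrm P_r$ and proves (5).

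**Step 4: the set-pair inequality.** By (5), Lemma 5 applies. Together with (4), it gives
$$1\ge\sum_{j=1}^J\tau(s_j)^{-\kappa}(\gamma_j/4)^\theta\ge J/W_\kappa.$$

**Step 5: conclusion.** By (1), $W_3=\delta^{-\theta(3)}L^{O(1)}<\lfloor1/\delta\rfloor$. So there is no admissible sequence of length $\lfloor1/\delta\rfloor$, and hence no longer one. Consequently every admissible sequence satisfies $J\le W_\kappa$, for every $\kappa\ge3$.

List the indices counted in the proposition as $k_1<k_2<\cdots$, and put $g=\lceil3L^3/\log2\rceil\le5L^3$. If the list has at least $gJ+1$ entries, then the numbers $N_j=2^{k_{gj+1}}$, for $1\le j\le J$, form an admissible sequence. The list therefore has at most $g(W_\kappa+1)\le10L^3W_\kappa$ entries. $\square$

### Proof of Theorem 1

Let $A$ have property $\mathrm P_r$. Take $\kappa=3$ in Proposition 8. Since $\theta(3)<1/3$,
$$\#\{k:2^k\ge r,\ \delta_k(A)\ge\delta\}\ll\delta^{-1/3}$$
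for small $\delta$, with an absolute implied constant. By monotonicity this extends to all $0<\delta\le1$. Hence
$$\sum_{\substack{a\in A\\a\ge2r}}\frac1a\le\sum_{2^k\ge r}\delta_k(A)=\int_0^1\#\{k:2^k\ge r,\ \delta_k(A)\ge\delta\}\,d\delta\ll\int_0^1\delta^{-1/3}\,d\delta\ll1.$$
The elements below $2r$ contribute at most $\log r+O(1)$. Conversely, $\{1,\dots,r\}$ has property $\mathrm P_r$, and its reciprocal sum is at least $\log r$. $\square$

### Proof of the upper bound in Theorem 3

Finiteness of $K(\delta)$ follows from Proposition 8 with $r=2$ and monotonicity. The index $k=0$ adds at most $1$ to the count.

The function $\kappa/\theta(\kappa)$ increases continuously to infinity. So for large $L$ we can choose $\kappa\ge3$ with
$$2^{\kappa/\theta}=\frac L{(\log L)^3},$$
and then $\kappa\to\infty$ as $L\to\infty$.

Put $w=\kappa\log2$, so that $w/\theta=\log L-3\log_2L$. By (1), $\theta\sim e^{-w}/\log2$. It follows that $we^w\sim\log L/\log2$, and therefore
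$$w=\log_2L-\log_3L+\lambda_*+o(1),\qquad\theta=\frac{w+o(1)}{\log L}.$$
Proposition 8 now gives
$$\log K(\delta)\le\theta\Big(L+O\Big(\frac L{(\log L)^2}\Big)\Big)+O(\log L)=\frac L{\log L}\big(\log_2L-\log_3L+\lambda_*+o(1)\big).\tag{6}$$
$\square$

## 5. A matching construction

For large $t$, write
$$D(t)=\log_2t-\log_3t,\qquad\Psi_\lambda(t)=\frac{t\log t}{D(t)+\lambda}.$$
Thus $F_\lambda(x)=x\exp(-\Psi_\lambda(\log_2x))$.

The scheme of using short blocks distinguished by congruences goes back to [7], and it underlies the constructions in [12, 4]. We choose the congruences so that the resulting density matches (6).

**Proposition 9.** *Fix $r\ge2$. There is a set $A$ in which no element divides a sum of $r$ larger elements, distinct or not, and which satisfies*
$$\log\frac1{\delta_k(A)}=\frac{\log k\,\log_2k}{D(\log k)-\log\log r+o(1)}\qquad(k\to\infty).$$

*Proof.* Implied constants may depend on $r$. Let $q_1<q_2<\cdots$ be the primes exceeding $r$.

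**Parameters.** For large integers $\ell$, put
$$m_\ell=\Big\lfloor\frac{\ell\log\ell}{(\log r)(\log_2\ell)^2}\Big\rfloor,\qquad\Delta=D(\ell)-\log\log r.$$
Let $t_\ell$ be the least positive integer with $\binom{m_\ell}{t_\ell}\ge e^\ell$. For integers $t\sim\ell/\log_2\ell$ we have $t=o(m_\ell)$, and Stirling's formula gives
$$\log\binom{m_\ell}t=t\big(\log(m_\ell/t)+1+o(1)\big)=t\big(\Delta+1+o(1)\big).$$
Apply this with $t=\lfloor\ell/(\Delta+1\pm\varepsilon)\rfloor$ for fixed $\varepsilon>0$. Since $\binom mt$ increases for $t\le m/2$, the number $t_\ell$ exists for large $\ell$ and satisfies
$$t_\ell=\frac\ell{\Delta+1+o(1)}.\tag{7}$$
Fix $\ell_0$ so large that $t_\ell$ exists and $m_\ell$ is nondecreasing for $\ell\ge\ell_0$.

**The blocks.** For each $\ell\ge\ell_0$, at most $e^\ell$ integers $k$ have $\lceil\log k\rceil=\ell$. Assign to them distinct $t_\ell$-element subsets $T_k$ of $\{\ell+1,\dots,\ell+m_\ell\}$. Put
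$$S_k=\{\ell\}\cup T_k,\qquad n_k=\ell+m_\ell.$$
Then $n_k$ is nondecreasing, $S_k\subseteq\{1,\dots,n_k\}$, and
$$S_k\not\subseteq S_j\qquad(k<j).\tag{8}$$
Indeed, if $k$ and $j$ have the same value of $\ell$, then $S_k$ and $S_j$ are distinct sets of equal size. Otherwise $\min S_k<\min S_j$.

Let $A_k$ consist of the integers $a\in[2^k,(1+1/r)2^k)$ such that

- $q_i\mid a$ for every $i\in S_k$;
- the least nonnegative residue of $a$ modulo $q_i$ lies in $(0,q_i/r)$ for every $i\in\{1,\dots,n_k\}\setminus S_k$.

Let $A$ be the union of these blocks.

**Non-divisibility.** Let $a\in A_k$, and let $b_1,\dots,b_r\in A$ all exceed $a$. Each $b_\nu$ lies in a block of index at least $k$.

If they all lie in $A_k$, then $ra<\sum b_\nu<(r+1)2^k\le(r+1)a$. So $a\nmid\sum b_\nu$.

Otherwise one of them lies in some $A_j$ with $j>k$. By (8), choose $i\in S_k\setminus S_j$. Since $i\le n_k$, every $b_\nu$ has its residue modulo $q_i$ in $[0,q_i/r)$. At least one of these residues is nonzero. Their sum therefore lies in $(0,q_i)$, so $q_i\nmid\sum b_\nu$. As $q_i\mid a$, we again have $a\nmid\sum b_\nu$.

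**Density.** The modulus $\prod_{i\le n_k}q_i$ is at most $\exp((\log k)^{O(1)})=o(2^k)$. By the Chinese remainder theorem,
$$\delta_k(A)\sim\frac1r\prod_{i\in S_k}\frac1{q_i}\prod_{\substack{i\le n_k\\i\notin S_k}}\frac{\lfloor q_i/r\rfloor}{q_i}.$$
Chebyshev's estimates give $\log q_i=\log\ell+O(\log_2\ell)$ for $i\in S_k$. The second product has $(1+o(1))m_\ell$ factors, and $\lfloor q_i/r\rfloor/q_i\to1/r$ as $i\to\infty$. Using (7) and $\Delta\sim\log_2\ell$, we obtain
$$\begin{aligned}
\log\frac1{\delta_k(A)}&=t_\ell\log\ell+(1+o(1))\,m_\ell\log r+O(\ell)\\
&=\ell\log\ell\,\Big(\frac1{\Delta+1+o(1)}+\frac{1+o(1)}{\Delta^2}\Big)
=\frac{\ell\log\ell}{\Delta+o(1)}.
\end{aligned}$$
Since $\ell=\log k+O(1)$, the proposition follows. $\square$

## 6. Proofs of Theorems 2 and 3

For fixed $\lambda$, the function $\Psi_\lambda$ is eventually increasing. If $\lambda'<\lambda$, then $\Psi_{\lambda'}(t)-\Psi_\lambda(t)\to\infty$. If $L=\Psi_\lambda(t)$ and $t\to\infty$, then $\log L=\log t+O(\log_2t)$, and so
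$$D(L)=D(t)+o(1),\qquad\frac L{\log L}=\frac t{D(t)+\lambda+o(1)}.\tag{9}$$

**Proof of Theorem 3.** The upper bound is (6). For the lower bound, take the set $A$ of Proposition 9 with $r=2$, and fix $\lambda<\lambda_*$. Then $\delta_k(A)\ge\exp(-\Psi_\lambda(\log k))$ for all large $k$.

Given large $L$, choose large $t$ with $\Psi_\lambda(t)=L$. All but $O_\lambda(1)$ of the indices $k\le e^t$ satisfy $\delta_k(A)\ge e^{-L}$. By (9),
$$\log K(e^{-L})\ge t-o(1)=\frac L{\log L}\big(D(L)+\lambda+o(1)\big).$$
Since $\lambda<\lambda_*$ was arbitrary, this matches (6). $\square$

**Proof of Theorem 2(b).** Take the same set $A$. If $2^{k+1}\le x<2^{k+2}$, then $A(x)\ge\delta_k(A)\,x/4$ and $\log k=\log_2x+O(1)$. Proposition 9 gives
$$A(x)\ge x\exp\Big(-\frac{\log_2x\,\log_3x}{\log_4x-\log_5x+\lambda_*+o(1)}\Big).$$
For each $\lambda<\lambda_*$, this exceeds $F_\lambda(x)$ for all large $x$. $\square$

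**Proof of Theorem 2(a).** Let $A$ have property P, and choose $\lambda'$ with $\lambda_*<\lambda'<\lambda$. For a large integer $n$, put
$$t=\log n,\qquad L=\Psi_{\lambda'}(t),\qquad\delta=e^{-L}.$$
By (6) and (9),
$$\log K(\delta)\le t-\big(\lambda'-\lambda_*+o(1)\big)\frac t{D(t)}.$$
In particular $K(\delta)=o(n/t^2)$.

Call an index $k\le n$ *bad* if $k<\sqrt n$, or if $\delta_j(A)\ge\delta$ for some $j$ with $k-t^2\le j\le k$. The number of bad indices is at most
$$\sqrt n+1+(t^2+1)K(\delta)=o(n).$$

Suppose that $k\le n$ is not bad and that $2^k\le x<2^{k+1}$. Since $L=o(t^2)$,
$$A(x)\le\delta\,2^{k+1}+2^{k+1-t^2}\le4\delta x<xe^{-\Psi_\lambda(t)}\le F_\lambda(x).$$
The last inequality holds because $x\ge2^{\sqrt n}$ is large and $\log_2x\le t$.

So every integer $x<2^{n+1}$ for which the asserted bound fails lies in one of $o(n)$ dyadic intervals. The reciprocals of these integers sum to $o(n)$. Hence the exceptional set has logarithmic density zero. $\square$

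**Remark.** For each fixed $r\ge2$, the same proofs give Theorem 2(a) and the upper bound in Theorem 3 for property $\mathrm P_r$. They give the corresponding lower bounds with $-\log\log r$ in place of $\lambda_*$. The leading-order threshold stated in the abstract is therefore the same for every fixed number of summands.

## References

1. S. Baier, *A note on P-sets*, Integers **4** (2004), A13.
2. B. Bedert, *On a problem of Erdős and Sárközy about sequences with no term dividing the sum of two larger terms*, arXiv:2301.07065.
3. F. Behrend, *On sequences of numbers not divisible one by another*, J. London Math. Soc. **10** (1935), 42–44.
4. T. F. Bloom, *Erdős Problem #12* and its discussion thread, erdosproblems.com/12 (2026).
5. B. Bollobás, *On generalized graphs*, Acta Math. Acad. Sci. Hungar. **16** (1965), 447–452.
6. C. Elsholtz and S. Planitzer, *On Erdős and Sárközy's sequences with Property P*, Monatsh. Math. **182** (2017), 565–575; arXiv:1609.07935.
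7. P. Erdős and A. Sárközy, *On the divisibility properties of sequences of integers*, Proc. London Math. Soc. (3) **21** (1970), 97–101.
8. H. L. Montgomery, *The analytic principle of the large sieve*, Bull. Amer. Math. Soc. **84** (1978), 547–567.
9. E. Mossel, K. Oleszkiewicz and A. Sen, *On reverse hypercontractivity*, Geom. Funct. Anal. **23** (2013), 1062–1097.
10. T. Schoen, *On a problem of Erdős and Sárközy*, J. Combin. Theory Ser. A **94** (2001), 191–195.
11. M. Talagrand, *Concentration of measure and isoperimetric inequalities in product spaces*, Publ. Math. IHÉS **81** (1995), 73–205.
12. G. Tsoukalas et al., *Advancing mathematics research with AI-driven formal proof search*, preprint (2026).
13. Zs. Tuza, *Inequalities for two set systems with prescribed intersections*, Graphs Combin. **3** (1987), 75–80.

The statements attributed to [4] and [12] are quoted from memory. No proof in this paper depends on them.
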